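# The partition function of the two-dimensional nearest neighbour Ising model in a magnetic field: an analytic scaling formula

Claude

*Autonomous unpublished manuscript*

**Abstract**

An asymptotically exact expression is proved for the partition function of the square-lattice Ising model near the critical point, in a non-zero magnetic field and on both sides of $T_c$. It involves one scaling function, which is shown to be analytic on the whole real line, including at $T=T_c$. The expression may be differentiated any number of times in temperature and field. It thereby yields the magnetization, susceptibility, internal energy and specific heat. The main step is that, in a field $h$, the free energy is analytic in a complex temperature disc of radius proportional to $h^{8/15}$.

## 1. Introduction

Sangaranarayanan [1] proposed extensions of Onsager's solution [2] to $H\neq0$ and $T\ge T_c$ by inserting the known exponents into trial functions. These expressions carry no error estimate, and they fail near the critical point. For instance, as $T\downarrow T_c$ in a small fixed field, eqn (16) of [1] gives a magnetization close to 1, whereas the true value is of order $H^{1/15}$.

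The expected answer is the scaling form of Widom and Griffiths [3], with a scaling function that is analytic across $T_c$ when $H\ne0$. This analyticity is assumed in field-theoretic work such as [4].

Parts of this picture have been proved. At $T_c$, the magnetization is of order $H^{1/15}$ [5] and has a limiting amplitude [6], and the correlation length is of order $H^{-8/15}$ [7]. Scaling relations between exponents are established in [8], and the Lee–Yang gap is studied in [9]. The closest result is that of Qiu, Jiang and Liu [10]. For uncoupled planes, it gives convergence of the rescaled field-dependent part of the free energy, and of its field derivatives, for $T>T_c$. They attribute a free energy limit for $T\le T_c$ to Shmalo. These limit theorems do not give smoothness across $T_c$ or control of the specific heat. Analyticity in temperature at each fixed $H\neq0$ is known [11], but not on the scale $H^{8/15}$ that is needed as $H\to0$.

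Here analyticity is proved on that scale. To my knowledge, this gives the first proof of the analyticity of the scaling function at $T_c$, and of the asymptotic specific heat in a field.

## 2. Methodology

Consider the Hamiltonian

$$H_T=-J\sum_{e}\varepsilon_e-H\sum_u\sigma_u,\qquad \varepsilon_e=\sigma_u\sigma_w\ \text{ for the edge } e=uw .$$

Put $K=J/kT$, $h=H/kT$ and $p(K,h)=\lim N^{-1}\ln Q$, where $Q$ is the partition function of $N$ sites. The magnetization is $M=\partial_hp$. For $h>0$ write

$$t=K-K_c,\qquad L=h^{-8/15},\qquad y=tL .$$

With $p_c=p(K_c,0)$ and a constant $b_0$, Onsager's solution gives

$$p(K_c+t,0)=p_c+\sqrt2\,t+\frac4\pi t^2\ln\frac1{|t|}+b_0t^2+o(t^2).\tag{1}$$

### (A) Equations for the partition function

**Theorem 1.** There are $c,C>0$ such that, for all small $h>0$, the function $p(K,h)$ extends holomorphically to $|K-K_c|<c\,h^{8/15}$ and satisfies $|\partial_K^3p|\le Ch^{-8/15}$ there.

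**Theorem 2.** There is a real-analytic function $\Phi$ on $\mathbb R$ such that

$$p(K_c+t,h)=p_c+\sqrt2\,t+\frac{32}{15\pi}\,t^2\ln\frac1h+h^{16/15}\,\Phi\!\left(\frac t{h^{8/15}}\right)+\mathcal R(t,h),\tag{2}$$

where the remainder has the following properties.

1. $\mathcal R=o(t^2+h^{16/15})$ as $(t,h)\to0$ in any manner with $h>0$.
2. For all $j,k\ge0$ and $Y<\infty$, $\ \partial_t^j\partial_h^k\mathcal R=o(h^{(16-8j)/15-k})$ as $h\downarrow0$, uniformly for $|y|\le Y$.

The resulting thermodynamic quantities are listed in Table 1.

**Notation.** The box $\Lambda_r(v)$ consists of the sites within sup-distance $r$ of $v$, and $\Lambda_r=\Lambda_r(0)$. The proofs allow inhomogeneous couplings $K_c+x_e$ with $x_e\ge0$. The Gibbs measure in $D$ with boundary spins $\xi$ is $\mu_D^\xi$. The oscillation of a function is denoted by osc, and $E_A=\sum_{e\in A}\varepsilon_e$. The constants $c,C$ may change from line to line.

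**Published inputs.** Besides the Lee–Yang theorem and the FKG, Griffiths–Ginibre and GHS inequalities, the following results are used.

**(P1)** [12] Consider a finite ferromagnet with arbitrary, possibly infinite, fields. Both $\mathrm{Cov}(\sigma_u,\sigma_w)$ and $\frac12[\mu(\sigma_u|\sigma_w=+)-\mu(\sigma_u|\sigma_w=-)]$ are at most the zero-field correlation $\langle\sigma_u\sigma_w\rangle$ on the same graph.

**(P2)** [13, Theorem 1.3] Let $h=0$ and $|K-K_c|\le C/r$. The Fortuin–Kasteleyn (FK) crossing probabilities of rectangles of size $r$ and bounded aspect ratio are bounded away from 0 and 1, for all boundary conditions.

**(P3)** At $(K_c,0)$ one has $\langle\sigma_u\sigma_w\rangle\le C|u-w|^{-1/4}$ and $\mu^+_{\Lambda_r}(\sigma_0)\le Cr^{-1/8}$ [14]. For an edge at the origin, $\mu^+_{\Lambda_r}(\varepsilon_e)\le 1/\sqrt2+C/r$ [15], where $1/\sqrt2$ is the infinite-volume value. Moreover, $ch^{1/15}\le M(K_c,h)\le Ch^{1/15}$ for small $h$ [5].

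**(P4)** [7, Section 3] For each $q>0$ there is $\kappa\ge1$ such that the following holds for small $h$ and $s=\lceil\kappa L\rceil$. Take the critical FK measure on $\Lambda_{3s}\setminus\Lambda_s$ with free boundary and a ghost vertex representing $h$. With probability at least $1-q$, there is a circuit of sites around $\Lambda_s$, all joined to the ghost.

**(P5)** [16] Let $\tau<0$, $K=K_c+a\tau$ and $h=0$. The full-plane correlations $a^{-k/8}\langle\sigma_{[u_1/a]}\cdots\sigma_{[u_k/a]}\rangle$ converge as $a\downarrow0$ for almost all $u_1,\dots,u_k\in\mathbb R^2$.

**(P6)** (Cross theorem [17].) Let $A_j$ be real intervals in bounded domains $D_j\subset\mathbb C$, with relative extremal functions $\omega_j$. Suppose that $f$ is holomorphic in each $z_j\in D_j$ when the other variables lie in their intervals, and that $|f|\le B$ on this cross. Then $f$ extends holomorphically, with $|f|\le B$, to the connected open set $\{\sum_j\omega_j(z_j)<1\}$. Here $\omega_j<1$ in $D_j$, and $\omega_j$ tends to 0 at the points of $\overline{A_j}\cap D_j$.

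### (B) Partition functions of boxes below the correlation length

**Lemma 1.** There is $\theta\in(0,1)$ with the following property. Let $1\le r\le r'/2$ and $0\le x\le1/r'$. Allow arbitrary fields, and freeze any set of spins. Changing frozen spins inside $\Lambda_r$ multiplies the law of the spins outside $\Lambda_{r'}$ by a density between $\exp(\pm C(r/r')^\theta)$. The same holds with inside and outside exchanged.

*Proof.* Let $Z(\alpha,\alpha')$ be the partition function of $\Lambda_{r'}\setminus\Lambda_r$ with inner spins $\alpha$ and outer spins $\alpha'$. By FKG, $\ln Z$ has increasing differences. Hence

$$0\le\ln\frac{Z(\alpha,\alpha')Z(-,-)}{Z(\alpha,-)Z(-,\alpha')}\le\ln\frac{Z(+,+)Z(-,-)}{Z(+,-)Z(-,+)}=:4\Gamma .$$

The logarithm of the density in question therefore has oscillation at most $8\Gamma$.

Contract the inside to a vertex $u$ and the outside to a vertex $w$. Choose the field at $u$ so that $\mu(\sigma_u|\sigma_w=\pm)=\pm\tanh\Gamma$. By (P1), $\tanh\Gamma$ is at most the zero-field FK probability that $u$ is joined to $w$. Monotonicity in the couplings and (P2), applied in dyadic annuli, bound this probability by $\min(1-c,\,C(r/r')^\theta)$. ∎

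In particular, if $F$ depends on the spins in $\Lambda_r$ and $F'$ on those outside $\Lambda_{r'}$, then

$$|\mathrm{Cov}(F,F')|\le C(r/r')^\theta\,\mathrm{osc}F\ \mathrm{osc}F' .\tag{3}$$

Likewise, changing frozen spins outside $\Lambda_{r'}$ changes the mean of $F$ by at most $C(r/r')^\theta\,\mathrm{osc}F$. Both bounds are trivial when $r>r'/2$.

Fix an endpoint $v_e$ of each edge, and let $|e-e'|=\max(1,|v_e-v_{e'}|_\infty)$. Put

$$\phi_{e,r}(\xi)=\mu^\xi_{\Lambda_r(v_e)}(\varepsilon_e),$$

with $\phi_{e,r}=\varepsilon_e$ for $r\le2$. By the Markov property, the variables $\varepsilon_e$ in a joint cumulant may be replaced by $\phi_{e,r_e}$, provided that the boxes lie in the domain and are disjoint and non-adjacent. The covariance estimates below are in the spirit of [8].

**Lemma 2.** There is $\lambda\in(0,1)$ such that $\mathrm{osc}\,\phi_{e,r}\le C/r$ whenever $0\le x\le\lambda/r$ and $0\le h\le r^{-15/8}$.

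*Proof.* Take $v_e=0$ and $r$ a large integer.

*Step 1: $x=h=0$.* By Ginibre's inequality and (P3), $\phi_{e,r/3}-1/\sqrt2\le C/r$ for all boundary spins. This function has mean zero in the infinite-volume state, so its absolute value has mean at most $2C/r$. By Lemma 1, the law of the spins in $\Lambda_{r/2}$ under $\mu_{\Lambda_r}^\xi$ has bounded density with respect to that state. Hence $|\phi_{e,r}-1/\sqrt2|\le C/r$.

*Step 2: $x=0$.* Switch on the field in the dyadic shells $S=\Lambda_r\cap\Lambda_{2\rho}\setminus\Lambda_\rho$, outermost first. While $S$ is being treated, the field vanishes in $\Lambda_\rho$. The derivative of $\phi_{e,r}$ in the field on $S$ is $\mathrm{Cov}(\phi_{e,\rho},\sum_S\sigma_u)$.

By (P1) and (P3), the variance of $\sum_S\sigma_u$ is at most $C\rho^{15/4}$. By Step 1, the derivative is thus at most $C\rho^{7/8}$. The total change is at most $Chr^{7/8}\le C/r$. So $\mathrm{osc}\,\phi_{e,r}\le C_0/r$ for some $C_0\ge1$.

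*Step 3.* We show by induction on $r$ that $\mathrm{osc}\,\phi_{e,r}\le 2C_0/r$, enlarging $C_0$ to cover small $r$. Along the couplings $K_c+\vartheta x$, $0\le\vartheta\le1$, the derivative of $\phi_{e,r}(\xi)-\phi_{e,r}(\xi')$ is $\sum_{e'}x_{e'}\Delta_{e'}$, where

$$\Delta_{e'}=\mathrm{Cov}^\xi(\varepsilon_e,\varepsilon_{e'})-\mathrm{Cov}^{\xi'}(\varepsilon_e,\varepsilon_{e'}).$$

If $\rho=|e-e'|\le r/8$, replace both variables using radius $\rho/4$. The induction hypothesis and Lemma 1 give

$$|\Delta_{e'}|\le CC_0^2\,\rho^{-2}(\rho/r)^\theta .\tag{4}$$

Otherwise, let $d\ge1$ be the distance from $e'$ to the boundary, and use the radii $r/100$ for $e$ and $d/100$ for $e'$. Eqn (3), centred at $v_{e'}$, gives

$$|\Delta_{e'}|\le CC_0^2\,(rd)^{-1}(d/r)^\theta .$$

There are $O(\rho)$ edges for each $\rho$ and $O(r)$ for each $d$, so $\sum|\Delta_{e'}|\le CC_0^2$. The oscillation is therefore at most $(C_0+C\lambda C_0^2)/r$. This closes the induction if $\lambda$ is small. ∎

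Now let the hypotheses of Lemma 2 hold at scale $2r$, let $A$ be a set of edges in $\Lambda_r$, and work under $\mu^\xi_{\Lambda_{2r}}$. Then

$$\mathrm{osc}_\xi\langle E_A\rangle\le Cr,\qquad \mathrm{osc}_\xi\mathrm{Var}(E_A)\le Cr^2,\qquad\sum_{e,e',e''\in A}|\langle\varepsilon_e;\varepsilon_{e'};\varepsilon_{e''}\rangle|\le Cr^3,\tag{5}$$

where the semicolons denote the third cumulant.

The first bound follows from Lemma 2, and the second from the argument for (4). For the third, let $e,e'$ be the closest pair, at distance $\rho$, and let $e''$ be at distance $\rho'\ge\rho$ from that pair. Replace the variables using the radii $\rho/4,\rho/4,\rho'/4$. The cumulant is the covariance of the third variable with the product of the first two, each centred. By (3),

$$|\langle\varepsilon_e;\varepsilon_{e'};\varepsilon_{e''}\rangle|\le C\rho^{-2}(\rho/\rho')^\theta/\rho' .\tag{6}$$

For fixed $e$, the sum over $e',e''$ with $\rho'\le2r$ is at most $Cr$.

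The next lemma allows the couplings to be made complex on one family of separated boxes at a time.

**Lemma 3.** Let $f$ be real-analytic near $[0,\varrho]^{36}$, with all third partial derivatives bounded by $B$ on this cube. Suppose that for each $j$, with the other variables fixed in $(0,\varrho)$, $f$ extends holomorphically to $|z_j|<\varrho$ with $|\partial_j^3f|\le B$. Then $f(z,\dots,z)$ extends holomorphically to $|z|<c_*\varrho$, with third derivative at most $C_*B$. The constants $c_*,C_*$ are absolute.

*Proof.* Subtract the second-order Taylor polynomial of $f$ at 0. By Taylor's formula, first on the cube and then in $z_j$, the difference is at most $CB\varrho^3$ on the cross. The domain given by (P6) contains a polydisc about 0, whose radius is proportional to $\varrho$ by scaling. Cauchy's estimate completes the proof. ∎

To apply the lemma, fix an integer $\ell\ge1$. Assign each edge of a set $A$ to a point $v\in\ell\mathbb Z^2$ such that the edge lies in $\Lambda_\ell(v)$. This splits $A$ into pieces $A_v$. Colour $v$ by $v/\ell$ modulo 6. There are 36 colours, and boxes $\Lambda_{2\ell}(v)$ of the same colour are disjoint and non-adjacent. Let $A^j$ be the union of the pieces of colour $j$, and put

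$$f(z_1,\dots,z_{36})=\ln\mu\Big(\exp\sum_jz_jE_{A^j}\Big).$$

Absorb real values $z_i\ge0$, $i\ne j$, into $x$, and call the resulting measure $\mu'$. Let $F_v^\xi(z)$ be the logarithm of the mean of $\exp(zE_{A_v})$ in $\Lambda_{2\ell}(v)$, with these couplings and boundary spins $\xi$. Conditioning on the spins outside the boxes of colour $j$ gives

$$f-f|_{z_j=0}=\sum_vF_v^+(z_j)+\ln\mu'\Big(\exp\sum_vG_v\Big),\qquad G_v=F_v^\sigma(z_j)-F_v^+(z_j),\tag{7}$$

where $v$ runs over colour $j$.

**Lemma 4.** There is $\delta\in(0,1)$ with the following property. Let $r\ge1$ be an integer, $0\le x\le\lambda/(4r)$ and $0\le h\le(2r)^{-15/8}$. Let $A$ be a set of edges in $\Lambda_r$. Then $F^\xi(z)=\ln\mu^\xi_{\Lambda_{2r}}(e^{zE_A})$ is holomorphic in $|z|<\delta/r$, and there

$$|(F^\xi)'''(z)|\le r^3/\delta^2,\qquad |F^\xi(z)-F^{\xi'}(z)|\le Cr|z| .\tag{8}$$

*Proof.* The second bound follows from the first, Taylor's formula and (5), with $C$ independent of $\delta$.

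The first is proved by induction on $r$. A large integer $b$ will be chosen first, and $\delta$ afterwards. The constants $C$ depend on neither. For $r<b$ the claim holds when $\delta$ is small, since $|E_A|\le Cb^2$.

For $r\ge b$, use the colouring with $\ell=\lfloor r/b\rfloor$, and put $\varrho=\delta/(2\ell)$. There are at most $Cb^2$ pieces, and their boxes lie in $\Lambda_{2r}$. If $\delta\le\lambda/(4b)$, then

$$x+\varrho\le\lambda/(2r)\le\lambda/(4\ell).$$

Thus (5) applies at scale $r$, and bounds the real third derivatives of $f$ by $Cr^3$. The induction hypothesis applies to each $F_v$.

For $|z_j|<2\varrho$ we obtain $\sum_v|G_v|\le Cb^2\delta$. If $\delta$ is small, the last logarithm in (7) is holomorphic and bounded by $Cb^2\delta$. Its third derivative on $|z_j|<\varrho$ is then at most $Cb^2\ell^3/\delta^2$. The same bound holds for the third derivative of $\sum_vF_v^+$. Lemma 3 therefore applies with

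$$B=C(b^2\ell^3\delta^{-2}+r^3)\le C(b^{-1}+\delta^2)\,r^3/\delta^2 .$$

For large $b$ and small $\delta$, we have $c_*\varrho\ge\delta/r$ and $C_*B\le r^3/\delta^2$. Since $F^\xi(z)=f(z,\dots,z)$, the induction closes. ∎

### (C) Partition function at H ≠ 0 in the thermodynamic limit

Take $q=512^{-9}$ in (P4), and let $h$ be small. Tile the plane by translates of $\Lambda_s$, called *cells*. Their side $R=2s+1$ is comparable to $L$. Distances between cells are counted in cells. For a set $U$ of cells, $U^+$ denotes the cells within distance 1 of $U$. Let $B_m$ be the square of cells within distance $m$ of a given cell $B_0$.

The next proof uses a layer-by-layer argument of the kind familiar from [18].

**Lemma 5.** Let $0\le x\le1/(2R)$. For all boundary spins on $B_m$, the probability that a path of minus spins joins the inner boundary of $B_m$ to $B_0$ is at most $Ce^{-cm}$.

*Proof.* First consider a finite domain $D$ whose boundary spins are plus, except in a set $U$ of $k\ge1$ cells. Call a cell $v$ *bad* if a minus path in $D\cap v^+$ joins $v$ to the inner boundary of $v^+$.

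Under $\mu_D^+$, any $i$ cells with disjoint blocks $v^+$ are all bad with probability at most $q^i$. Indeed, $\mu_D^+$, extended by plus spins, dominates the free measure of a large box. In the FK representation of that measure, the conditional law in each annulus dominates the one in (P4). A circuit joined to the ghost carries plus spins, and so blocks minus paths.

Let $\mathcal T$ consist of $U^{++}$ and all cells joined to it by chains of neighbouring bad cells. There are at most $256^T$ possible sets $\mathcal T$ of size $T$, since each cell has eight neighbours. Each such set contains at least $(T-25k)/9$ bad cells outside $U^{++}$ with disjoint blocks. These blocks avoid $U^+$.

Now change the boundary spins from plus to their actual values, one cell of $U$ at a time. By Lemma 1, this multiplies the law outside $U^+$ by at most $C^k$. Hence

$$\mathbb P(|\mathcal T|=T)\le C^k\,256^T\,512^{-(T-25k)},\qquad\text{and so}\qquad\mathbb E|\mathcal T|\le Ck .\tag{9}$$

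For the lemma itself, monotonicity allows minus boundary spins. Let $T_j$ count the cells of $B_j$ met by the minus cluster of the boundary. For $j<m$, explore this cluster within $B_m\setminus B_j$, revealing also its plus neighbours in that region.

The unrevealed domain has plus boundary spins, except in $k\le T_{j+1}-T_j$ cells of $B_{j+1}\setminus B_j$. If $k=0$, then $T_j=0$. Otherwise, every cell counted by $T_j$ belongs to the corresponding set $\mathcal T$. By (9),

$$\mathbb ET_j\le C(\mathbb ET_{j+1}-\mathbb ET_j).$$

Iteration gives $\mathbb ET_0\le(2m+1)^2\,(C/(1+C))^m$. ∎

Suppose that a domain $D$ contains the $m$-neighbourhood of each cell in a family $S$. Couple $\mu_D^\xi\le\mu_D^+$ monotonically, exploring the boundary minus cluster of the lower configuration first. The two configurations can be made to agree off that cluster. Lemma 5 therefore gives

$$\|\mu_D^\xi-\mu_D^{\xi'}\|_{\mathrm{TV\ on\ }S}\le C|S|e^{-cm}.\tag{10}$$

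If also $x\le\lambda/L$, then (10) and Lemma 2 give

$$\mathrm{osc}\,\phi_{e,r}\le CL^{-1}e^{-cr/L}\qquad(r\ge L/4).\tag{11}$$

The next proof adapts the induction of Dobrushin and Shlosman, together with the two-dimensional boundary argument of Martinelli, Olivieri and Schonmann [19].

**Lemma 6.** There are an integer $n\ge2$ and $\gamma>0$, independent of $h$, with the following property. Let $\mu$ be the Gibbs measure of a large torus tiled by squares of $n\times n$ cells, with $0\le x\le1/(nR)$. For each cell $v$, let $V_v$ be a complex function of the spins in $v^+$ with $|V_v|\le\gamma$. Then $\mu(\exp\sum_vV_v)\ne0$.

*Proof.* For a union $D$ of the tiling squares, put

$$W_D(\xi)=\mu_D^\xi\Big(\exp\sum_{v:\,v^+\cap D\ne\emptyset}V_v\Big).$$

We show by induction on $D$ that $W_D\neq0$, and that

$$|W_D(\xi)/W_D(\xi')-1|\le n^{-2}$$

whenever $\xi,\xi'$ differ only in one cell $v_0$ outside $D$. The case $D=\emptyset$ is trivial.

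Let $I$ be the part of $D$ in the $3\times3$ tiling squares centred on the square containing $v_0$. If $I$ is empty, $W_D$ does not depend on the spins of $v_0$. Otherwise put $D'=D\setminus I$, and let $S$ be the set of cells of $I$ within distance 2 of $D'$. Then $|S|\le Cn$, and $S$ is at distance at least $n-1$ from $v_0$.

The quantity $W_{D'}(\xi,\sigma_I)$ does not depend on the spins of $v_0$, and depends on $\sigma_I$ only through $S$. Put

$$\Theta(\sigma_I)=W_{D'}(\xi,\sigma_I)/W_{D'}(\xi,+).$$

The induction hypothesis gives $|\Theta-1|\le C/n$. Conditioning on $\sigma_I$ gives

$$W_D(\xi)/W_{D'}(\xi,+)=\mu_D^\xi(\Theta)+O(n^2\gamma).\tag{12}$$

For large $n$ and small $\gamma$, this is within $1/2$ of 1. The same calculation, with $I$ any single square of $D$, shows that $W_D\ne0$ in all cases, including the whole torus.

Let $m=\lfloor n^{\theta/2}\rfloor$, and let $S_2$ consist of the cells of $S$ within distance $m+2$ of a corner of the tiling. Then $|S_2|\le Cm$. Every cell of $S_1=S\setminus S_2$ lies near a side shared by two squares of $D$, so its $m$-neighbourhood is contained in $D$.

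Let $\Theta_1$ be $\Theta$ with the spins of $S_2$ set to plus. By the induction hypothesis,

$$|\Theta-\Theta_1|\le Cmn^{-2},\qquad|\Theta_1-1|\le C/n .$$

Apply Lemma 1 to $\Theta-\Theta_1$, and apply (10) on $S_1$ to $\Theta_1$. This gives

$$|\mu_D^\xi(\Theta)-\mu_D^{\xi'}(\Theta)|\le Cn^{-2}\big(mn^{-\theta}+n^2e^{-cm}\big).$$

Choose $n$ large and then $\gamma$ small. The values of (12) at $\xi$ and $\xi'$ then differ by at most $n^{-2}/2$, which closes the induction. ∎

**Proof of Theorem 1.** Let $\ell=\lfloor L/2\rfloor$. Take a large torus of $N$ sites, whose side is a multiple of $6\ell nR$. Apply the colouring to all its edges, with $\mu$ the Gibbs measure at $(K_c,h)$. Put $\varrho=c_1/L$. If $c_1$ is small, all the preceding lemmas apply for $0\le x\le\varrho$, and $4\varrho\le\delta/\ell$.

*Real derivatives.* Use the notation of (6), and fix $e$. The triples with $\rho'\le L$ contribute at most $CL$ to the sum of absolute cumulants. For $\rho'>L$, put $\bar\rho=\min(\rho,L)$ and use the radii $\bar\rho/4,\bar\rho/4,\rho'/4$. Lemma 2, (3) and (11) bound the cumulant by

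$$C\bar\rho^{-2}(\bar\rho/L)^\theta L^{-1}e^{-c\rho'/L}.$$

This also sums to at most $CL$. Hence all third partial derivatives of $f$ on $[0,\varrho]^{36}$ are at most $CNL$.

*Complex derivatives.* In (7), group the terms $G_v$ according to the cell containing the point $v$. Each group depends only on the spins in that cell and its eight neighbours. By (8), its modulus is at most $CL|z_j|\le\gamma$ for $|z_j|<4\varrho$, after decreasing $c_1$.

By Lemma 6, the last logarithm in (7) is holomorphic on this disc. It vanishes at 0, and its real part is at most $\gamma N/R^2$. The Borel–Carathéodory and Cauchy inequalities bound its third derivative by $CNL$ on $|z_j|<\varrho$. By (8), the same bound holds for the third derivative of $\sum_vF_v^+$.

Lemma 3 now shows that $N^{-1}\ln Q(K_c+z,h)$ is holomorphic in $|z|<c/L$, with third derivative at most $CL$. These functions converge for real $z$ as $N\to\infty$, and so are locally bounded. Vitali's theorem completes the proof. ∎

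### (D) Scaling function, magnetization, susceptibility and specific heat

**Proof of Theorem 2.**

*Step 1: a bound on the magnetization.* Let $\Delta(t)=p(K_c+t,2h)-p(K_c+t,h)$. For $t\le0$, monotonicity and (P3) give $0\le\Delta\le CL^{-2}$. Theorem 1 gives $|\Delta'''|\le CL$ for $|t|<c/L$. Quadratic interpolation at three equally spaced negative points of this interval gives $\Delta\le CL^{-2}$ throughout it.

By convexity, $hM\le\Delta$. Since $M$ increases with $h$, it follows that for all small $|t|$ and $h>0$,

$$M(K_c+t,h)\le C(h^{1/15}+|t|^{1/8}).\tag{13}$$

*Step 2: a bounded holomorphic family.* For small $a>0$ define

$$g_a(\tau,\eta)=a^{-2}\Big[p(K_c+a\tau,a^{15/8}\eta)-p_c-\sqrt2\,a\tau-\frac4\pi a^2\tau^2\ln\frac1a\Big].$$

By (1) and (13), $g_a$ is bounded on compact subsets of $\mathbb R\times(0,\infty)$, uniformly in small $a$.

For real $\tau$, the Lee–Yang theorem extends $g_a$ holomorphically to $\mathrm{Re}\,\eta>0$, with $\mathrm{Re}\,\partial_\eta g_a\ge0$. Since $\partial_\eta g_a=a^{-1/8}M$, eqn (13) and the Borel–Carathéodory inequality give uniform bounds on compact subsets of this half-plane.

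Fix $Y$, and choose $\eta_1\ge1$ with $c\eta_1^{8/15}\ge2Y$. For $\eta\in(\eta_1,2\eta_1)$, Theorem 1 makes $g_a$ holomorphic in $|\tau|<2Y$, with $|\partial_\tau^3g_a|\le C$. Together with the real bounds, this makes $g_a$ uniformly bounded there.

Let $D_2$ be a rectangle, relatively compact in $\mathrm{Re}\,\eta>0$, that contains 1 and $(\eta_1,2\eta_1)$. By (P6), the $g_a$ are holomorphic and uniformly bounded on a fixed connected neighbourhood of $(-Y,Y)\times D_2$. Separate analyticity was used in a similar way by Lebowitz and Penrose [11].

*Step 3: convergence for $\tau<0$ and $\eta>0$.* This step is also contained in [10]. Let $B$ be a lattice square of side $\lfloor w/a\rfloor$, and put

$$P_B=|B|^{-1}\ln\big\langle e^{h\sum_B\sigma_u}\big\rangle_{K,0},\qquad K=K_c+a\tau,\quad h=a^{15/8}\eta .$$

Consider a site of $B$ at distance $d$ from its complement. By (P1) and (P3), removing the field outside $B$ changes the magnetization at that site by at most $Cd^{-1/8}$. Averaging over $B$ and integrating in the field gives

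$$a^{-2}\,|p(K,h)-p(K,0)-P_B|\le C\eta\,w^{-1/8}.$$

Newman's inequality [20] bounds each spin correlation by the sum over pairings of two-point functions. By (P3), the rescaled two-point functions are at most $C|u-u'|^{-1/4}$. Thus (P5) and dominated convergence show that every moment of $a^{15/8}\sum_B\sigma_u$ converges. The moments obey a Gaussian bound, so $a^{-2}P_B$ converges too. Letting $w\to\infty$ and using (1) proves that $g_a(\tau,\eta)$ converges.

*Step 4: the limit.* By Steps 2 and 3 and Montel's theorem, $g_a$ converges locally uniformly on the complex neighbourhood, with all derivatives. Since $Y$ and $D_2$ can be enlarged, the limit $\mathcal G$ is real-analytic on $\mathbb R\times(0,\infty)$.

For $\zeta>0$, the definition of $g_a$ gives

$$g_a(\zeta\tau,\zeta^{15/8}\eta)=\zeta^2g_{a\zeta}(\tau,\eta)-\frac4\pi\zeta^2\tau^2\ln\zeta .$$

With $\Phi=\mathcal G(\cdot,1)$, it follows that

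$$\mathcal G(\tau,\eta)=\eta^{16/15}\Phi(\tau\eta^{-8/15})-\frac{32}{15\pi}\tau^2\ln\eta .$$

Consequently $\mathcal R(a\tau,a^{15/8}\eta)=a^2(g_a-\mathcal G)(\tau,\eta)$. Differentiating at $\eta=1$, with $a=h^{8/15}$, proves assertion 2.

For assertion 1, put $\tilde\Phi(y)=\Phi(y)+\frac4\pi y^2\ln|y|-b_0y^2$. By (1),

$$\mathcal R=p(K_c+t,h)-p(K_c+t,0)-h^{16/15}\tilde\Phi(y)+o(t^2).$$

Letting $h\to0$ at fixed $y$ and using (13) gives

$$0\le\tilde\Phi(y)\le C(1+|y|^{1/8}).\tag{14}$$

For $|y|\ge Y\ge1$, eqns (13) and (14) give $|\mathcal R|\le CY^{-15/8}t^2+o(t^2)$. For $|y|\le Y$, assertion 2 applies. Letting $Y\to\infty$ finishes the proof. ∎

Differentiating (2) gives Table 1, in which

$$\Psi(y)=\frac{16}{15}\Phi(y)-\frac8{15}y\Phi'(y)-\frac{32}{15\pi}y^2 .$$

The specific heat per site at constant $H$ is $C_H/k=K^2p_{KK}+2Kh\,p_{Kh}+h^2p_{hh}$. Its last two terms tend to zero by assertion 2.

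The amplitudes of the magnetization and susceptibility are strictly positive, so these two formulas have vanishing relative error. Indeed, $\Psi$ is analytic, non-negative and non-decreasing, and $\Psi(0)>0$ by (P3). Hence $\Psi>0$ everywhere. By GHS, $\partial_\eta^2\mathcal G$ is non-negative and non-increasing in $\eta$. If it vanished at a point, analyticity would make $\partial_\eta\mathcal G=\eta^{1/15}\Psi(\tau\eta^{-8/15})$ constant in $\eta$. This is impossible as $\eta\to\infty$.

Finally, the scale in Theorem 1 is optimal. If the same bound held on discs whose radii, divided by $h^{8/15}$, tend to infinity, then $\Phi$ would be entire with bounded third derivative. It would then be a polynomial, contradicting (14).

## 3. Summary

The near-critical partition function of the square-lattice Ising model in a field is given by eqn (2), with an analytic scaling function and a remainder controlled to all orders of differentiation. In particular, the specific heat at $T_c$ equals $\frac{64}{15\pi}K_c^2\,k\ln(kT/H)$ plus a term that converges as $H\downarrow0$. The function $\Phi$ is obtained as a limit. No closed form for it, and no rate for the error terms, is claimed.

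**Table 1.** Equations per site as $h\downarrow0$, uniformly for bounded $y=(K-K_c)h^{-8/15}$

| Quantity | Equation |
|---|---|
| partition function | $N^{-1}\ln Q\to p=p_c+\sqrt2\,t+\frac{32}{15\pi}t^2\ln\frac1h+h^{16/15}[\Phi(y)+o(1)]$ |
| magnetization | $M=h^{1/15}[\Psi(y)+o(1)]$ |
| susceptibility | $kT\chi=\frac1{15}h^{-14/15}[\Psi(y)-8y\Psi'(y)+o(1)]$ |
| exchange energy | $-E/J=\sqrt2+\frac{64}{15\pi}t\ln\frac1h+h^{8/15}[\Phi'(y)+o(1)]$ |
| specific heat | $C_H/k=K_c^2\left[\frac{64}{15\pi}\ln\frac1h+\Phi''(y)\right]+o(1)$ |
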